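# The Orlicz-Brunn-Minkowski theory: volumes of projection bodies and Petty's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $L_p$ and Orlicz Petty projection inequalities of Lutwak, Yang, and Zhang bound the volume of the polar of a projection body. We prove the stronger statement, conjectured by Petty in the classical case, that ellipsoids minimize the volume of the projection body itself. For $L_p$ projection bodies in $\mathbb R^n$ this is shown for $1\le p\le c\,n^{3/5}(\log n)^{-2/5}$, where $c$ is an absolute constant. For Orlicz projection bodies it is shown in all sufficiently high dimensions, for every convex function $\varphi$ with $\log\varphi(t)=o(t^2)$. Only ellipsoids give equality. A stronger form of the sharp affine $L_p$ Sobolev inequality follows. Some restriction on $p$ is needed, since the inequality fails when $p>n+4$.

## 1. Introduction

Each extension of the Brunn-Minkowski theory has been measured by two kinds of inequalities, those that relate volume to an addition and those of affine isoperimetric type. Gardner, Hug, and Weil [8] supplied the Orlicz theory with its addition and with inequalities of the first kind. Their paper ends at the conjectured log-Brunn-Minkowski inequality, which has since been proved for $o$-symmetric bodies in [17] and for centered bodies by Liu, Sun, and Xiong [12]. Here we take up the second kind.

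The basic object is the Orlicz projection body of Lutwak, Yang, and Zhang [16], which appears in [8] as an Orlicz-Minkowski integral of line segments. Let $\Phi$ be the set of convex functions $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$ and $\varphi(1)=1$. If $\varphi\in\Phi$ and $L$ is a convex body with the origin in its interior, then $\Pi_\varphi L$ is defined by
$$h_{\Pi_\varphi L}(u)=\inf\left\{\lambda>0:\int_{S^{n-1}}\varphi\left(\frac{|u\cdot v|}{\lambda h_L(v)}\right)d\overline V_n(L,v)\le1\right\},\tag{1}$$
where $\overline V_n(L,\cdot)$ is the normalized cone measure. When $\varphi(t)=t^p$, we write $\Pi_pL$. This is a dilatate of the $L_p$ projection body of [14], and of the classical projection body when $p=1$.

The Petty projection inequality and its $L_p$ and Orlicz versions [14], [16] state that $V((\Pi_\varphi L)^\circ)/V(L)$ is largest for the unit ball $B^n$. By the Blaschke-Santaló inequality, they would all follow from
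$$V(\Pi_\varphi L)\,V(L)\ \ge\ V(\Pi_\varphi B^n)\,V(B^n).\tag{2}$$
For $\varphi(t)=t$, (2) is Petty's conjecture [19] of 1971. Lutwak [13] studied equivalent forms, and Saroglou and Zvavitch [21] and Ivaki [11] obtained results near the ball. It was settled in 2026, for $n=3$ in [4] and for $n\ge4$ in [18]. For $\varphi(t)=t^2$, the body $\Pi_2L$ is an ellipsoid, so (2) is equivalent to the inequality in [14]. A related multilinear problem for general $p$ was raised by Haddad [10]. We know of no other $\varphi$ for which (2) has been proved.

Our main result, Theorem 5.5, establishes (2) for $\varphi(t)=t^p$ whenever
$$1\le p\le c_0\,n^{3/5}(\log n)^{-2/5},\tag{3}$$
where $c_0>0$ is an absolute constant. In Theorem 6.1 we prove (2) for every $\varphi\in\Phi$ with $\log\varphi(t)=o(t^2)$, provided $n\ge n_0(\varphi)$. This includes all functions of polynomial or exponential growth. In both theorems, only ellipsoids give equality. Corollary 7.1 strengthens, in the range (3), the affine Sobolev inequalities of Zhang [23] and of Lutwak, Yang, and Zhang [15].

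One cannot expect (2) to hold without restriction. If $L$ is $o$-symmetric, then $\Pi_pL\subset L^\circ$, and $\Pi_pL\to L^\circ$ as $p\to\infty$. Thus (2) connects Petty's problem with Mahler's, where ellipsoids are not the minimizers. In Proposition 7.2 we show that (2) fails for all $p>n+4$. We do not close the gap between this bound and (3). Nor do we compute $c_0$ or $n_0(\varphi)$, so our results say nothing in low dimensions.

The proofs begin with a class reduction in the spirit of Lutwak's. We then test the cone measure against the gradient of a norm at a uniformly distributed direction, in a position where the norm has no quadratic spherical harmonics. This device, and the bilinear harmonic estimate adapted in Section 6, come from the treatment of $p=1$ in [18]. (We describe [4] and [18] from memory, and use nothing from them without proof.) The main new ingredient is in Section 5. The averaged gradient, initially defined only on the sphere, is the boundary value of the gradient of a *convex* function on the ball. Its Hessian is an explicit positive average of Hessians of the norm. The required volume is therefore bounded below by a Monge-Ampère integral, and this is what allows $p$ to grow faster than $\sqrt n$.

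## 2. Definitions and preliminaries

We refer to [22] for convex bodies and to [9] for spherical harmonics. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. We put $\kappa_n=V(B^n)$ and $\operatorname{vr}(K)=(V(K)/\kappa_n)^{1/n}$.

Throughout, $\theta$ is uniformly distributed on $S^{n-1}$, with first coordinate $\theta_1$, and $G$ is a standard Gaussian vector in $\mathbb R^n$. For functions on $S^{n-1}$, $\|\cdot\|_p$ is the $L_p$ norm for the uniform probability measure, and $\|\cdot\|=\|\cdot\|_2$. For matrices, $|\cdot|$ is the Hilbert-Schmidt norm. We put $c_{n,p}=\|\theta_1\|_p$.

If $K$ is an $o$-symmetric convex body, *the norm of $K$* is the norm $g$ with unit ball $K$. Then $\operatorname{vr}(K)^n=\mathbb E\,g(\theta)^{-n}$, and $h_K(\nabla g(\theta))=1$ almost surely. We call $K$ an *$L_p$ zonoid* if $h_K(u)^p=\int|u\cdot y|^p\,d\nu(y)$ for some measure $\nu$ in $\mathbb R^n$.

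Let $\mathcal K^n_{oo}$ be the class of convex bodies with the origin in their interiors. For $L\in\mathcal K^n_{oo}$, let $\nu_L$ be the image of $\overline V_n(L,\cdot)$ under $v\mapsto v/h_L(v)$. Minkowski's first inequality states that for each convex body $W$,
$$\int h_W\,d\nu_L=\frac{V_1(L,W)}{V(L)}\ge\frac{\operatorname{vr}(W)}{\operatorname{vr}(L)},\tag{4}$$
with equality if and only if $L$ and $W$ are homothetic. The inequality persists for compact convex $W$. We have $\Pi_\varphi(AL)=A^{-t}\Pi_\varphi L$ for $A\in GL(n)$ (see [16]), so the left-hand side of (2) is $GL(n)$ invariant.

Let $\mathcal H_k$ be the space of spherical harmonics of degree $k$, and let $f_k$ be the component of a function $f$ in $\mathcal H_k$. Put $\lambda_k=k(k+n-2)$. Let $P_k$ be the Legendre polynomial of dimension $n$ and degree $k$, so that $|P_k|\le P_k(1)=1$ on $[-1,1]$, and
$$\mathbb E\,P_k(\theta_1)^2=\frac1{\dim\mathcal H_k},\qquad \dim\mathcal H_k\ge\binom{n+k-2}{k}.$$
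By the Funk-Hecke theorem, convolution with a kernel $\omega(u\cdot\theta)$ multiplies $\mathcal H_k$ by $\mathbb E[\omega(\theta_1)P_k(\theta_1)]$. For $q>-1$ and even $k$, Rodrigues' formula gives
$$\frac{\mathbb E[|\theta_1|^qP_k(\theta_1)]}{\mathbb E|\theta_1|^q}=\prod_{i=0}^{k/2-1}\frac{q-2i}{n+q+2i}.\tag{5}$$

Functions on $S^{n-1}$ to which $\nabla$ or $\nabla^2$ is applied are extended to be homogeneous of degree 1. If $Y\in\mathcal H_k$, then on $S^{n-1}$ the entries of $\nabla Y$ lie in $\mathcal H_{k-1}\oplus\mathcal H_{k+1}$, and those of $\nabla^2Y$ lie in $\mathcal H_{k-2}\oplus\mathcal H_k\oplus\mathcal H_{k+2}$. Integration by parts and Bochner's formula yield
$$\mathbb E|\nabla Y|^2=(1+\lambda_k)\|Y\|^2,\qquad \mathbb E|\nabla^2Y|^2=(\lambda_k-1)(\lambda_k-n+1)\|Y\|^2,\tag{6}$$
and $\operatorname{tr}\nabla^2Y=(n-1-\lambda_k)Y$.

## 3. The deviation of a norm from the Euclidean norm

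For a norm $g$ with $\mathbb E\,g(\theta)=1$, we write $\delta=g-1$ on $S^{n-1}$ and put
$$b(g)=\max_{S^{n-1}}g,\qquad \Delta(g)=\mathbb E\min\{n\delta^2,|\delta|\}.$$
Then $b(g)\ge1$ is the Lipschitz constant of $g$. Since $g(\theta)\ge b(g)|\theta\cdot\xi|$ for some unit vector $\xi$, we have $b(g)\le C\sqrt n$. Also $\Delta(g)\le2\,\mathbb E\,\delta_-\le2$, and $\Delta(g)=0$ only for the Euclidean norm.

**Lemma 3.1.** *Let $g$ be the norm of $K$, with $\mathbb E\,g(\theta)=1$. Then*
$$\log\operatorname{vr}(K)\ge c\,\Delta(g)\qquad\text{and}\qquad\|\delta\|^2\le\frac{8\,b(g)}{\sqrt n}\,\Delta(g).$$

*Proof.* Write $\Delta=\Delta(g)$. Suppose that $n\Delta\le6$. Since $e^{-t}\ge1-t+e^{-1}\min\{t^2,|t|\}$ and $\mathbb E\,\delta=0$,
$$\mathbb E\,g^{-n}\ge\mathbb E\,e^{-n\delta}\ge1+e^{-1}n\Delta\ge e^{cn\Delta}.$$
If $n\Delta\ge6$, we use $g^{-n}\ge(1+\delta_-)^n-1$ and Jensen's inequality to get
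$$\mathbb E\,g^{-n}\ge(1+\Delta/2)^n-1\ge e^{n\Delta/3}-1\ge e^{n\Delta/6}.$$
This proves the first inequality.

Let $a=2b(g)/\sqrt n$. By the Poincaré inequality on the sphere, $\|\delta\|^2\le b(g)^2/(n-1)\le a^2/2$, so $F=(|\delta|-a)_+$ vanishes with probability at least $1/2$. Applying the Poincaré inequality to $F$, we obtain
$$\mathbb E\,F^2\le2\operatorname{Var}F\le a^2\,\mathbb P(|\delta|>a)\le\mathbb E\min\{|\delta|,a\}^2.$$
As $na\ge1$, we have $\min\{|\delta|,a\}^2\le a\min\{n\delta^2,|\delta|\}$. Hence
$$\|\delta\|^2\le2\,\mathbb E\min\{|\delta|,a\}^2+2\,\mathbb E\,F^2\le4a\Delta.\qquad\square$$

We call a norm $g$ *isotropic* if
$$\mathbb E\,g(\theta)=1\qquad\text{and}\qquad\mathbb E[\nabla g(\theta)\otimes\theta]=I/n.\tag{7}$$
Every norm becomes isotropic after a linear change of variables: minimize $\mathbb E\,g(A\theta)$ over $A\in SL(n)$ and rescale (see [7]). If $S$ is symmetric and traceless, then $\mathbb E[\nabla g\cdot S\theta]=(n+1)\mathbb E[g\,\theta\cdot S\theta]$, and if $S$ is antisymmetric, then $\mathbb E[\nabla g\cdot S\theta]=0$. Thus (7) says exactly that $\delta$ involves only harmonics of even degree $k\ge4$.

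**Lemma 3.2.** *Let the norm $g$ of $K$ be isotropic.*

(i) *We have $b(g)\le C\sqrt{n/\log n}$.*

(ii) *If $K$ is an $L_p$ zonoid with $p\ge2$, then $b(g)\le C\sqrt p$.*

*Proof.* Choose a unit vector $\xi$ with $g(\xi)=b=b(g)$, and put $m=\mathbb E\,g(G)=\mathbb E|G|\le\sqrt n$. The Hessian $A=\nabla^2g$ is a measure with values in the positive semidefinite matrices. We write $\mathbb E$ also for integrals of the Gaussian density against such measures. Integration by parts and (7) give $\mathbb E\,A=(m/n)I$.

(i) Let $G'$ be the component of $G$ orthogonal to $\xi$. By Jensen's and Markov's inequalities, $g(G')\le2m$ with probability at least $1/2$. On this event, the convex function $t\mapsto g(G'+t\xi)$ is at least $6m$ at $t=\pm t_0$, where $t_0=8m/b$. Its second derivative therefore has mass at least $b$ in $[-t_0,t_0]$. Consequently,
$$\frac mn=\mathbb E\,A(\xi,\xi)\ge\frac{b}{2\sqrt{2\pi}}\,e^{-t_0^2/2}.$$
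Since $b\ge1$, this gives $t_0^2\ge\frac12\log n$ for large $n$, which proves (i).

(ii) The norm $h=h_K$ is that of a subspace of $L_p$, so by [2],
$$h(y+\eta)^2+h(y-\eta)^2\le2h(y)^2+2(p-1)h(\eta)^2.$$
As $g^2/2$ and $h^2/2$ are Legendre transforms of each other, it follows that
$$g(x+z)^2+g(x-z)^2\ge2g(x)^2+\frac{2g(z)^2}{p-1}.$$
Hence, almost everywhere,
$$g\,\partial_\xi^2g+(\partial_\xi g)^2\ge b^2/(p-1).\tag{8}$$
The function $\partial_\xi g$ is odd. The Gaussian $L_1$ Poincaré inequality [20] and the Cauchy-Schwarz inequality give
$$\mathbb E|\partial_\xi g(G)|\le\sqrt{\pi/2}\;\mathbb E|A\xi|\le\sqrt{\pi/2}\,\big(\mathbb E\,A(\xi,\xi)\;\mathbb E\operatorname{tr}A\big)^{1/2}\le\sqrt{\pi/2}.$$
So with probability at least $1/2$, both $|\partial_\xi g(G)|\le6$ and $g(G)\le4m$. By (8),
$$\frac mn=\mathbb E\,A(\xi,\xi)\ge\frac1{8m}\left(\frac{b^2}{p-1}-36\right),$$
and therefore $b^2\le44(p-1)$. $\square$

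## 4. Reduction to an inequality for a single norm

Fix $\varphi\in\Phi$, and define $s>0$ by $\mathbb E\,\varphi(s|\theta_1|)=1$. Then $\Pi_\varphi B^n=s^{-1}B^n$, so (2) reads
$$\operatorname{vr}(\Pi_\varphi L)\operatorname{vr}(L)\ge1/s.$$
Let $\varphi'$ be the right derivative and $\varphi^*$ the Young conjugate of $\varphi$. Put
$$\psi(t)=\varphi'(s|t|)\operatorname{sgn}t,\qquad\psi_1=\mathbb E[\theta_1\psi(\theta_1)].$$
Since $t\varphi'(t)\ge\varphi(t)$, we have $s\psi_1\ge1$. Equality in Young's inequality gives $\mathbb E\,\varphi^*(|\psi(\theta_1)|)=s\psi_1-1$.

For a norm $g$, define the $o$-symmetric compact convex set
$$W_\varphi(g)=\operatorname{cl}\left\{\psi_1^{-1}\,\mathbb E[\chi(\theta)\nabla g(\theta)]:\ \mathbb E\,\varphi^*(|\chi(\theta)|)\le s\psi_1-1\right\},$$
where $\chi$ ranges over measurable functions. It contains the points
$$w(x)=\psi_1^{-1}\,\mathbb E[\psi(x\cdot\theta)\nabla g(\theta)],\qquad x\in S^{n-1}.\tag{9}$$
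For the Euclidean norm, $w(x)=x$. When $\varphi(t)=t^p$, we write $W_p(g)$, and the duality of $L_p$ spaces shows that
$$h_{W_p(g)}(u)=\|u\cdot\nabla g\|_p\,/\,c_{n,p}.\tag{10}$$

**Lemma 4.1.** *Let $L\in\mathcal K^n_{oo}$, and suppose that the norm $g$ of $K=\Pi_\varphi L$ is isotropic and satisfies*
$$\operatorname{vr}(W_\varphi(g))\operatorname{vr}(K)\ge e^{c\Delta(g)}.\tag{11}$$
*Then* (2) *holds. If equality holds, then $L$ is a ball, which is $o$-symmetric if $\varphi$ is strictly convex.*

*Proof.* Let $W=W_\varphi(g)$. By Young's inequality, for all $y\in\mathbb R^n$,
$$\mathbb E\,\varphi(|y\cdot\nabla g(\theta)|)\ge\psi_1h_W(y)-(s\psi_1-1).$$
Integrate with respect to $\nu_L$. Since $h_K(\nabla g(\theta))=1$, the definition (1) and Fubini's theorem show that the left-hand side integrates to 1. Hence $\int h_W\,d\nu_L\le s$, and (4) yields $\operatorname{vr}(W)\le s\operatorname{vr}(L)$. With (11), this gives
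$$\operatorname{vr}(K)\operatorname{vr}(L)\ge e^{c\Delta(g)}/s,$$
which implies (2).

Suppose that equality holds. Then $\Delta(g)=0$, so $K=B^n$ and $W\supset B^n$. Equality throughout forces $W=B^n$ and equality in (4). Thus $L$ is a ball and $\int|y|\,d\nu_L(y)=s$. The function $F(r)=\mathbb E\,\varphi(r|\theta_1|)$ satisfies $\int F(|y|)\,d\nu_L(y)=1=F(s)$. If $\varphi$ is strictly convex, so is $F$, and the equality condition for Jensen's inequality shows that $h_L$ is constant. $\square$

## 5. The $L_p$ inequality

In this section, $\varphi(t)=t^p$, $n\ge10$, and $1\le p\le n/10$. Since (9) is unaffected by a constant factor in $\psi$, we take $\psi(t)=|t|^{p-1}\operatorname{sgn}t$.

Let $g$ be an isotropic norm, assumed for now to be smooth away from the origin. Let $G_0$ be a standard Gaussian variable independent of $G$. For $x\in B^n$, define
$$w(x)=\frac1\Lambda\,\mathbb E\Big[\psi\big(x\cdot G+\sqrt{1-|x|^2}\,G_0\big)\nabla g(G)\Big],\qquad\Lambda=\mathbb E|G|^{p-1}\;\mathbb E|\theta_1|^p.\tag{12}$$
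This map is continuous on $B^n$. By the homogeneity of $\psi$ and $\nabla g$, it agrees with (9) on $S^{n-1}$.

**Lemma 5.1.** *In the open unit ball, $w$ is the gradient of a smooth convex function, and*
$$Dw(x)=M(x):=\frac1\Lambda\,\mathbb E\big[\omega(x,G)\nabla^2g(G)\big],\tag{13}$$
*where $\omega(x,G)=(H_{1-|x|^2}\psi)'(x\cdot G)\ge0$ and $H_t\psi(\tau)=\mathbb E\,\psi(\tau+\sqrt t\,G_0)$. Moreover, $w(B^n)\subset W_p(g)$.*

*Proof.* We have $\Lambda w(x)=\mathbb E[(H_{1-|x|^2}\psi)(x\cdot G)\nabla g(G)]$. By the heat equation,
$$\frac{\partial}{\partial x_i}(H_{1-|x|^2}\psi)(x\cdot G)=G_i\,\omega-x_i\,(H_{1-|x|^2}\psi)''(x\cdot G)=G_i\,\omega-\frac{\partial\omega}{\partial G_i}.$$
Gaussian integration by parts now gives (13). Since $\psi$ is increasing, $\omega\ge0$, so $M(x)$ is symmetric and positive semidefinite.

Let $x\in B^n$ and $u\ne o$, and choose $t\ge0$ with $x+tu\in S^{n-1}$. Then $u\cdot w(x)\le u\cdot w(x+tu)\le h_{W_p(g)}(u)$. $\square$

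Let $w_0$ and $M_0$ be the corresponding objects for the Euclidean norm. Write $M=M_0+M_\delta$, where $M_\delta$ is given by (13) with $g$ replaced by $\delta$.

**Lemma 5.2.** *Let $0<r<1$. The matrix $M_0(r\theta)$ is positive definite, and $X=M_0^{-1/2}M_\delta M_0^{-1/2}$, evaluated at $r\theta$, satisfies*
$$\mathbb E\operatorname{tr}X=0,\qquad\mathbb E|X|^2\le Cp^2\|\delta\|^2,\qquad\mathbb E(\operatorname{tr}X)^2\le Cp^2\|\delta\|^2.$$

*Proof.* The Hessian $\nabla^2g$ is homogeneous of degree $-1$. Hence $u\mapsto M(ru)$ is obtained from the restriction of $\nabla^2g$ to $S^{n-1}$ by convolving each entry with a nonnegative even kernel. Let $\mu_j$ be the multipliers of this kernel, so that $\mu_0>0$. We claim that for even $j$,
$$|\mu_j|\le|a_j|\,\mu_0,\qquad\text{where}\quad a_j=\prod_{i=0}^{j/2-1}\frac{p-2-2i}{n+p-2+2i}.\tag{14}$$

By continuity in $p$, we may assume that $p>1$. Let $G'=rG+\sqrt{1-r^2}\,G''$, with $G''$ an independent copy of $G$. Then $\omega(ru,G)=\mathbb E[\psi'(u\cdot G')\mid G]$. Write $G=R\theta$ and $G'=R'\theta'$ in polar coordinates. For $Y\in\mathcal H_j$,
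$$\mu_jY(u)=\frac{p-1}\Lambda\,\mathbb E\big[(R')^{p-2}R^{-1}\,|u\cdot\theta'|^{p-2}\,Y(\theta)\big].$$
The law of $(G,G')$ is rotation invariant. Conditioning on $R$, $R'$, and $\theta\cdot\theta'$, and using the Funk-Hecke theorem and (5), we find that
$$\mu_j=a_j\,\frac{p-1}\Lambda\;\mathbb E|\theta_1|^{p-2}\;\mathbb E\big[(R')^{p-2}R^{-1}P_j(\theta\cdot\theta')\big].$$
Since $|P_j|\le1$, (14) follows.

Next we claim that
$$|a_j|\,\lambda_{j+2}\le6p\qquad\text{for all even }j\ge2.\tag{15}$$
This is clear for $j=2$. Replacing $j$ by $j+2$ multiplies the left-hand side by
$$\frac{|p-2-j|}{n+p-2+j}\cdot\frac{(j+4)(j+n+2)}{(j+2)(j+n)}.$$
If $j\le p-2$, this is at most $2p/n\le1$. Otherwise the first factor is at most $(j+1)/(j+n-1)$, and the product is at most
$$\frac{(j+3)(j+n+2)}{(j+n-1)(j+n)}\le1.$$
This proves (15).

The Hessian of the Euclidean norm at $\theta$ is $I-\theta\otimes\theta$, so
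$$M_0(ru)=(1-1/n)\mu_0I-\mu_2(u\otimes u-I/n).$$
This matrix has one eigenvalue $\alpha$ on $u^\perp$ and an eigenvalue $\beta$ in the direction $u$. Since $|a_2|\le1/4$, both lie in $[\mu_0/2,2\mu_0]$.

Let $A_j$ be the component of degree $j$ of $\nabla^2\delta$ on $S^{n-1}$. As $\delta_0=\delta_2=0$, we have $A_0=0$. By (6), for even $j\ge2$,
$$\big(\mathbb E|A_j|^2\big)^{1/2}\le\lambda_{j+2}\big(\|\delta_{j-2}\|+\|\delta_j\|+\|\delta_{j+2}\|\big).$$
From (14) and (15) we obtain
$$\mathbb E|M_\delta(r\theta)|^2=\sum_j\mu_j^2\,\mathbb E|A_j|^2\le C\mu_0^2p^2\|\delta\|^2$$
and
$$\mathbb E(\operatorname{tr}M_\delta(r\theta))^2=\sum_{k\ge4}\mu_k^2(\lambda_k-n+1)^2\|\delta_k\|^2\le C\mu_0^2p^2\|\delta\|^2.$$
The two required bounds follow, because $|X|\le2|M_\delta|/\mu_0$ and
$$\operatorname{tr}X=\alpha^{-1}\operatorname{tr}M_\delta+(\beta^{-1}-\alpha^{-1})\,\theta\cdot M_\delta\theta.$$

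Finally, $\mathbb E\operatorname{tr}X$ is a rotation-invariant linear functional of $\delta$. It vanishes because the average of $\delta$ over all rotations is zero. $\square$

**Lemma 5.3.** *Let $X$ be a random symmetric $n\times n$ matrix with $I+X$ positive semidefinite. Suppose that $\mathbb E\operatorname{tr}X=0$, $\mathbb E|X|^2\le S$, and $\mathbb E(\operatorname{tr}X)^2\le S$. Then*
$$\mathbb E\det(I+X)\ge1-7S\qquad\text{and}\qquad\mathbb E\det\big((1+n^{-2})I+X\big)\ge e^{-8S\log n}.$$

*Proof.* For $t\ge-1/2$, we have $\log(1+t)\ge t-t^2$. On the event $\Omega=\{|X|\le1/2\}$, it follows that $\det(I+X)\ge1+\operatorname{tr}X-|X|^2$. Off $\Omega$ the determinant is nonnegative, and $\mathbb P(\Omega^c)\le4S$. Hence
$$\mathbb E\det(I+X)\ge1-4S-S-\mathbb E[1_{\Omega^c}\operatorname{tr}X]\ge1-7S.$$
For the second inequality, apply $\log(1+n^{-2}+t)\ge t-8t^2\log n$, valid for $t\ge-1$, to the eigenvalues of $X$. Then use Jensen's inequality. $\square$

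**Theorem 5.4.** *If $n\ge10$, $1\le p\le n/10$, and $g$ is any isotropic norm, then*
$$V(W_p(g))\ge\kappa_n\exp\big(-Cp^2\|\delta\|^2\log n\big).$$

*Proof.* Averaging $g$ over rotations against a smooth approximate identity gives smooth isotropic norms that converge to $g$. Their gradients converge boundedly and almost everywhere. By (10), we may therefore assume that $g$ is smooth.

The map $w_0$ is radial, has positive definite derivative, and is the identity on $S^{n-1}$. So it maps $B^n$ bijectively onto itself, and $\kappa_n^{-1}\det M_0(x)\,dx$ is a rotation-invariant probability measure in $B^n$. With respect to this measure, Lemmas 5.1 and 5.2 show that $X$ satisfies the hypotheses of Lemma 5.3 with $S=Cp^2\|\delta\|^2$.

The gradient of a smooth convex function is injective on the set where the Hessian is nonsingular. With $W=W_p(g)$, Lemma 5.1 therefore gives
$$V(W)\ge\int_{B^n}\det M\,dx=\kappa_n\,\mathbb E\det(I+X)\ge\kappa_n(1-7S).$$
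This proves the theorem when $S\le1/14$.

Now let $S>1/14$. By (10) and (7), for $u\in S^{n-1}$,
$$h_W(u)\ge\mathbb E[(u\cdot\nabla g(\theta))(u\cdot\theta)]=1/n,$$
so $W\supset n^{-1}B^n$. The map $(1-1/n)w+n^{-2}w_0$ is the gradient of a convex function, and by convexity of $W$ it takes values in $W$. Hence
$$V(W)\ge\kappa_n(1-1/n)^n\,\mathbb E\det\big((1+n^{-2})I+X\big)\ge\tfrac14\,\kappa_ne^{-8S\log n}\ge\kappa_ne^{-CS\log n}.\qquad\square$$

**Theorem 5.5.** *There is an absolute constant $c_0>0$ such that the following statements hold whenever $1\le p\le c_0n^{3/5}(\log n)^{-2/5}$.*

(i) *If $K$ is an $L_p$ zonoid whose norm $g$ is isotropic, then $\operatorname{vr}(W_p(g))\operatorname{vr}(K)\ge e^{c\Delta(g)}$.*

(ii) *For all $L\in\mathcal K^n_{oo}$,*
$$V(\Pi_pL)\,V(L)\ge V(\Pi_pB^n)\,V(B^n).$$
*When $p>1$, equality holds if and only if $L$ is an $o$-symmetric ellipsoid. When $p=1$, it holds if and only if $L$ is an ellipsoid.*

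*Proof.* If $c_0$ is small, the hypothesis forces $n$ to be large and $p\le n/10$. By Lemma 3.1 and Theorem 5.4,
$$n\log\big(\operatorname{vr}(W_p(g))\operatorname{vr}(K)\big)\ge\left(cn-Cp^2\,\frac{b(g)}{\sqrt n}\,\log n\right)\Delta(g).$$
If $p<2$, the subtracted term is at most $C\log n$. If $p\ge2$, Lemma 3.2(ii) bounds it by
$$Cp^{5/2}n^{-1/2}\log n\le Cc_0^{5/2}n.$$
In both cases it is at most $cn/2$ when $c_0$ is small. This proves (i).

The body $\Pi_pL$ is an $L_p$ zonoid, and after a linear transformation of $L$ its norm is isotropic. The inequality in (ii) and the necessity of the equality conditions now follow from (i) and Lemma 4.1. Their sufficiency follows from $GL(n)$ invariance and the translation invariance of $\Pi_1$. $\square$

## 6. The Orlicz inequality

For general $\varphi$, the function $\psi$ is not homogeneous and the extension (12) is not available. When $\varphi$ is fixed and $n$ is large, a bilinear estimate can take its place.

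**Theorem 6.1.** *Let $\varphi\in\Phi$ satisfy $\log\varphi(t)=o(t^2)$ as $t\to\infty$. There is an $n_0(\varphi)$ such that for all $n\ge n_0(\varphi)$ and $L\in\mathcal K^n_{oo}$,*
$$V(\Pi_\varphi L)\,V(L)\ge V(\Pi_\varphi B^n)\,V(B^n).$$
*If equality holds, then $L$ is an ellipsoid. If $\varphi$ is strictly convex, equality holds if and only if $L$ is an $o$-symmetric ellipsoid.*

*Proof.* By Lemma 4.1 and $GL(n)$ invariance, it suffices to prove (11) for every isotropic norm $g$. Below, $C_\varphi$ denotes constants that depend only on $\varphi$.

Jensen's inequality gives $\varphi(s\,\mathbb E|\theta_1|)\le1$. Hence $s\le C\sqrt n$ and $\psi_1\ge1/s\ge c/\sqrt n$. We have $\varphi'(t)\le\varphi(t+1)$, and $\sqrt n\,\theta_1$ is subgaussian uniformly in $n$. The growth assumption therefore yields $\mathbb E\,\psi(\theta_1)^2\le C_\varphi$. By the Cauchy-Schwarz inequality, the multiplier of the kernel $\psi/\psi_1$ on $\mathcal H_j$ is at most $C_\varphi(n/\dim\mathcal H_j)^{1/2}$ in absolute value.

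For Lipschitz functions $f$ and $g$ on $S^{n-1}$, put
$$\mathcal B(f,g)=\psi_1^{-1}\,\mathbb E\big[\psi(\theta\cdot\theta')\,\nabla f(\theta')\cdot\nabla g(\theta)\big],$$
where $\theta'$ is an independent copy of $\theta$. This form is rotation invariant and continuous on the Sobolev space $H^1$. By Schur's lemma,
$$\mathcal B(f,g)=\sum_k\beta_k\,\mathbb E[f_kg_k],$$
and $\beta_0=1$. By (6) and the bound on the multipliers, for $k\ge4$,
$$\beta_k^2\le C_\varphi\,q_k,\qquad q_k=n(1+\lambda_k)^2\binom{n+k-3}{k-1}^{-1}.$$
Here $q_4\le C$, and for $n\ge9$ and $k\ge4$,
$$\frac{q_{k+2}}{q_k}\le\left(\frac{k+2}k\right)^4\frac{k(k+1)}{(n+k-1)(n+k-2)}\le1.$$
Thus $|\beta_k|\le C_\varphi$ for all even $k\ge4$.

Let $W'$ be an $o$-symmetric convex body containing $W_\varphi(g)$. Write its norm as $\tau f$, where $\tau>0$ and $\mathbb E\,f(\theta)=1$. Since $w(x)\in W'$, we have $\tau\nabla f(x)\cdot w(x)\le\tau f(w(x))\le1$ for almost all $x\in S^{n-1}$. Averaging over $x$ and recalling that $g_2=0$, we get
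$$1/\tau\ge\mathcal B(f,g)\ge1-C_\varphi\|f-1\|\,\|g-1\|.$$
By Lemmas 3.1 and 3.2(i),
$$\|f-1\|^2\le C\Delta(f)\qquad\text{and}\qquad\|g-1\|^2\le C(\log n)^{-1/2}\Delta(g).$$
As $\Delta(f),\Delta(g)\le2$, it follows for large $n$ that
$$-\log\tau\ge-C_\varphi(\log n)^{-1/4}\big(\Delta(f)+\Delta(g)\big).$$
Applying the first inequality of Lemma 3.1 to both $f$ and $g$, we obtain
$$\log\big(\operatorname{vr}(W')\operatorname{vr}(K)\big)\ge-\log\tau+c\Delta(f)+c\Delta(g)\ge\frac c2\,\Delta(g),$$
provided $n\ge n_0(\varphi)$. Letting $W'$ decrease to $W_\varphi(g)$ gives (11). $\square$

## 7. A Sobolev inequality and the range of $p$

Let $1\le p<n$ and $p^*=np/(n-p)$. Let $S_{n,p}$ be the best constant in the Sobolev inequality $\|\nabla f\|_{L_p}\ge S_{n,p}\|f\|_{L_{p^*}}$ in $\mathbb R^n$. Its anisotropic form [1], [6] states that
$$\|h_W(\nabla f)\|_{L_p}\ge S_{n,p}\operatorname{vr}(W)\,\|f\|_{L_{p^*}}\tag{16}$$
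for every $o$-symmetric convex body $W$. For nonzero $f\in W^{1,p}(\mathbb R^n)$, define the convex body $K_f$ by $h_{K_f}(u)=\|u\cdot\nabla f\|_{L_p}$.

**Corollary 7.1.** *If $p$ satisfies* (3), *then*
$$\operatorname{vr}(K_f)\ge c_{n,p}\,S_{n,p}\,\|f\|_{L_{p^*}},\tag{17}$$
*and the constant is best possible.*

*Proof.* The body $K_f$ is an $L_p$ zonoid. After a volume-preserving linear change of variables and multiplication of $f$ by a constant, its norm $g$ is isotropic. Let $W=W_p(g)$. By (10) and Fubini's theorem,
$$\|h_W(\nabla f)\|_{L_p}^p=c_{n,p}^{-p}\;\mathbb E\,h_{K_f}(\nabla g(\theta))^p=c_{n,p}^{-p}.$$
Now (17) follows from (16) and Theorem 5.5(i). For radial $f$, we have $K_f=c_{n,p}\|\nabla f\|_{L_p}B^n$, so the constant cannot be improved. $\square$

The affine Sobolev inequalities of [23] and [15] are (17) with $\operatorname{vr}(K_f)$ replaced by $1/\operatorname{vr}(K_f^\circ)$. By the Blaschke-Santaló inequality, the latter quantity is strictly larger unless $K_f$ is an ellipsoid.

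**Proposition 7.2.** *If $n\ge2$ and $p>n+4$, then* (2) *with $\varphi(t)=t^p$ fails for some smooth $o$-symmetric convex bodies arbitrarily close to $B^n$.*

*Proof.* Let $Y\in\mathcal H_4$ with $\|Y\|=1$, and put $\lambda=\lambda_4=4(n+2)$. For small $\varepsilon$, let $L_\varepsilon$ have support function $h=1+\varepsilon Y$ and curvature function $\rho$. Define $F_\varepsilon=h^{1-p}\rho\,/\operatorname{vr}(L_\varepsilon)^{n-p}$. If (2) holds for $L_\varepsilon$, then Jensen's inequality and (4) give
$$J:=\mathbb E\big[|\theta\cdot\theta'|^pF_\varepsilon(\theta)F_{-\varepsilon}(\theta')\big]=\big(\operatorname{vr}(L_\varepsilon)\operatorname{vr}(L_{-\varepsilon})\big)^p\int h_{\Pi_pL_\varepsilon}^p\,d\nu_{L_{-\varepsilon}}\ge c_{n,p}^p.$$

On the other hand, $\rho=1+\varepsilon(n-1-\lambda)Y+O(\varepsilon^2)$. By the symmetry of mixed volumes, the coefficient of $\varepsilon^2$ in $\rho$ has mean $(n-2)(n-1-\lambda)/2$. Also $\operatorname{vr}(L_\varepsilon)^n=\mathbb E[h\rho]$. With $d=\lambda+p-n=3n+8+p$, these facts yield
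$$F_\varepsilon=1-\varepsilon\,d\,Y+O(\varepsilon^2),\qquad\mathbb E\,F_\varepsilon=1+\tfrac12\,p\,d\,\varepsilon^2+O(\varepsilon^3).$$
Hence, by (5),
$$\frac J{c_{n,p}^p}=1+\varepsilon^2p\,d\left(1-\frac{(p-2)(3n+8+p)}{(n+p)(n+p+2)}\right)+O(\varepsilon^3).$$
The expression in parentheses equals $(n+4)(n+4-p)/((n+p)(n+p+2))$, which is negative. So $J<c_{n,p}^p$ for small $\varepsilon\ne0$, a contradiction. $\square$

**Remark 7.3.** We do not know whether (2) holds for all $1\le p\le n$. Since $c_{n,n}^n=2^{1-n}$, the case $p=n$ would give $V(L)V(L^\circ)\ge2^{1-n}\kappa_n^2$ for $o$-symmetric $L$. A proof of that case would therefore contain the Bourgain-Milman inequality [3], with the exponential rate found by Kuperberg [5].
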